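\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem*{assumptions}{The Assumptions}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\I}{\mathbf{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
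\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\Orb}{\mathfrak{P}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\crit}{crit}
\DeclareMathOperator{\post}{post}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title[Prime orbit theorems for non-hyperbolic rational maps]{Prime orbit theorems for non-hyperbolic rational maps:\\ multipliers and holonomies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the periodic orbits of a rational map by the size of their multipliers, allowing critical or parabolic points in the Julia set. Suppose that the map is topological Collet--Eckmann or geometrically finite, and is not a power, Chebyshev, or Latt\`es map. Then the number of primitive periodic orbits whose multiplier has modulus at most $T$ is $\Li(T^\delta)+\bigO(T^{\delta-\epsilon})$, where $\delta$ is the Hausdorff dimension of the Julia set. Unless the Julia set lies in a circle, the arguments of the multipliers equidistribute with a power saving. Both statements follow from a zero-free strip for twisted zeta functions, which we establish under a general condition of a gap at infinity. For every rational map outside the three families above, we also prove a local limit theorem for the multipliers of the points of period $n$, valid down to exponentially small scales.
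\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{History and motivations}

The primitive closed geodesics of a hyperbolic manifold are distributed much like the prime numbers. H.~Huber \cite{Hu61} made this precise for compact surfaces. After the work of G.~A.~Margulis, such \emph{Prime Orbit Theorems} were extended to Axiom~A flows by W.~Parry and M.~Pollicott (see \cite{PP90}). A power saving in the error term corresponds to a zero-free strip for a zeta function. The method of D.~Dolgopyat \cite{Dol98} produces such strips, as M.~Pollicott and R.~Sharp \cite{PoSh98} showed. For geometrically finite Kleinian groups, closed geodesics and their holonomies were counted by G.~A.~Margulis, A.~Mohammadi, and H.~Oh \cite{MMO14}, and Dolgopyat's method was carried out in the presence of cusps by J.~Li, W.~Pan, and P.~Sarkar \cite{LP23, LPS23}.

In Sullivan's dictionary, the complex length of a closed geodesic corresponds to the logarithm of the multiplier of a periodic orbit of a rational map $f$. The counting problem on this side therefore concerns the \emph{geometric potential} $\log|f'|$. F.~Naud \cite{Na05} solved it for $z^2+c$ with $c<-2$. H.~Oh and D.~Winter \cite{OW17} solved it, together with the equidistribution of holonomies, for all hyperbolic rational maps. For the same class, R.~Sharp and A.~Stylianou \cite{SS22} obtained a local limit theorem for multipliers.

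Z.~Li and T.~Zheng \cite{LZ23a, LZ23b} proved Prime Orbit Theorems for expanding Thurston maps, which have critical points in the Julia set. Their weights are H\"older continuous, so the geometric potential is excluded. They single it out as the remaining case, and refer to work in progress by Z.~Li and J.~Rivera-Letelier on topological Collet--Eckmann maps, of which we have seen no text. Counting results without error terms, which apply in particular to parabolic rational maps, are due to M.~Pollicott and M.~Urba\'nski \cite{PoU21}; see also the announcement \cite{Fi} on counting preimages. We know of no non-hyperbolic rational map for which the count by multipliers had been obtained with a power saving.

There are two obstacles. First, one has to replace the finite Markov partition by an induced system with infinitely many branches, as in the work of F.~Przytycki and J.~Rivera-Letelier \cite{PRL07, PRL11}. Such a system misses infinitely many periodic orbits, and these have to fit into the error term. Second, the Gibbs measures of the induced system need not be doubling, while the argument of \cite{OW17} relies on doubling.

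\subsection{Main results}

Let $f$ be a rational map of degree $d\geq 2$ with Julia set $J$. All but finitely many periodic orbits of $f$ are repelling. We call a repelling primitive periodic orbit a \emph{cycle}, and write $\Orb(f)$ for the set of cycles. A cycle $\tau$ has a period $|\tau|$, a multiplier $\lambda(\tau)$, and a holonomy $\hol(\tau)\coloneqq\lambda(\tau)/|\lambda(\tau)|$. For an arc $S$ of the unit circle $\mathbb{S}^1$, with normalized length $|S|$, put
\[
\pi_f(T,S)\coloneqq\card\{\tau\in\Orb(f): |\lambda(\tau)|\leq T,\ \hol(\tau)\in S\},\qquad \pi_f(T)\coloneqq\pi_f(T,\mathbb{S}^1).
\]

The map $f$ is \emph{exceptional} if it is conjugate to $z^{\pm d}$, to plus or minus a Chebyshev polynomial, or to a Latt\`es map. It is \emph{geometrically finite} if each critical point in $J$ is preperiodic; parabolic points are allowed. It is \emph{topological Collet--Eckmann} if there is $\chi>0$ with $|\lambda(\tau)|\geq e^{\chi|\tau|}$ for all $\tau\in\Orb(f)$. By \cite{PRLS03}, this is equivalent to the usual topological definition. We write $\Li(y)\coloneqq\int_2^y \mathrm{d}u/\log u$.

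\begin{thmx}[Prime Orbit Theorem for the geometric potential]\label{thmA}
Let $f$ be a rational map of degree at least $2$ that is topological Collet--Eckmann or geometrically finite, and let $\delta$ be the Hausdorff dimension of $J$. The following are equivalent:
\begin{enumerate}
\item[(i)] $f$ is not exceptional.
\item[(ii)] $\pi_f(T)\sim\Li(T^\delta)$ as $T\to+\infty$.
\item[(iii)] $\pi_f(T)=\Li(T^\delta)+\bigO(T^{\delta-\epsilon})$ as $T\to+\infty$, for some $\epsilon>0$.
\end{enumerate}
If these hold and $J$ is not contained in a circle, then for some $\epsilon>0$, uniformly in the arc $S$,
\[
\pi_f(T,S)=|S|\Li(T^\delta)+\bigO(T^{\delta-\epsilon}).
\]
\end{thmx}

Hyperbolic maps belong to both classes, so Theorem~\ref{thmA} contains the counting theorem of \cite{OW17}. It applies to all postcritically-finite rational maps and to all Collet--Eckmann maps, and hence by \cite{AM05} to $z^2+c$ for Lebesgue almost every real $c$. No passage to an iterate is needed.

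The two classes have a common feature, which is all that the proof uses. Call a point $x$ of a cycle $\tau$ \emph{$r$-univalent} if, for each $n\in\N$, some holomorphic branch of $f^{-n}$ on the spherical ball $B(x,2r)$ maps $x$ into $\tau$. Let $N_r(\tau)$ be the number of $r$-univalent points of $\tau$. From now on, $\delta$ denotes the hyperbolic dimension of $f$, that is, the supremum of the dimensions of the conformal expanding repellers in $J$. For the maps in Theorem~\ref{thmA} it equals the Hausdorff dimension of $J$.

\begin{definition}\label{defGap}
Let $\delta_\infty\in[0,+\infty]$ be the infimum of all $t>0$ for which there exist $r,\eta>0$ with
\begin{equation}\label{eqGap}
\sum_{\tau\in\Orb(f):\ N_r(\tau)\leq\eta\log|\lambda(\tau)|}|\lambda(\tau)|^{-t}<+\infty .
\end{equation}
We say that $f$ has a \emph{gap at infinity} if $\delta_\infty<\delta$.
\end{definition}

The cycles in (\ref{eqGap}) play the part of closed geodesics that spend most of their time outside a compact set. The definition is modeled on the critical gap conditions of \cite{DOP00, ST21}.

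\begin{thmx}[Prime Orbit Theorem under a gap at infinity]\label{thmB}
The conclusions of Theorem~\ref{thmA} hold for every rational map of degree at least $2$ with a gap at infinity, where $\delta$ is the hyperbolic dimension.
\end{thmx}

\begin{rem}
Some hypothesis is needed. By the real a priori bounds (see \cite[Chapter~VI]{dMvS93}), the Feigenbaum polynomial has infinitely many cycles with uniformly bounded multipliers, so that $\pi_f(T)=+\infty$ for large $T$. We do not know whether a gap at infinity is necessary for a power saving.
\end{rem}

Theorem~\ref{thmB} is deduced from the analytic properties of the twisted zeta functions
\[
\zeta_f(s,\ell)\coloneqq\prod_{\tau\in\Orb(f)}\bigl(1-\hol(\tau)^\ell|\lambda(\tau)|^{-s}\bigr)^{-1},\qquad \ell\in\Z .
\]
We call $\ell\in\Z$ \emph{permitted} if $\ell=0$ or $J$ is not contained in a circle.

\begin{thmx}[A uniform zero-free strip]\label{thmC}
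Let $f$ be a non-exceptional rational map of degree at least $2$ with a gap at infinity. There exist $\epsilon,C>0$ such that the following holds for each permitted $\ell$. The product $\zeta_f(s,\ell)$ converges absolutely for $\Re(s)>\delta$. It extends to a non-vanishing holomorphic function on $\Re(s)\geq\delta-\epsilon$, apart from a simple pole at $s=\delta$ when $\ell=0$. Moreover,
\begin{equation}\label{eqLogDer}
\biggl|\frac{\zeta_f'(s,\ell)}{\zeta_f(s,\ell)}+\frac{\mathbf{1}_{\ell=0}}{s-\delta}\biggr|\leq C(1+|\Im(s)|+|\ell|)\qquad\text{for }|\Re(s)-\delta|\leq\epsilon .
\end{equation}
\end{thmx}

\begin{thmx}[Maps with a gap at infinity]\label{thmD}
If $f$ is topological Collet--Eckmann, then $\delta_\infty=0$. If $f$ is geometrically finite, then $\delta_\infty<\delta$.
\end{thmx}

When periodic points are ordered by period, the same method needs no hypothesis on the critical orbits. Let $\chi_f$ be the Lyapunov exponent of the measure of maximal entropy. For $I\subseteq\R$ and $S\subseteq\mathbb{S}^1$, let $P_n(I,S)$ be the number of repelling fixed points $x$ of $f^n$ whose multiplier $\lambda=(f^n)'(x)$ satisfies $\log|\lambda|-n\chi_f\in I$ and $\lambda/|\lambda|\in S$.

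\begin{thmx}[Multipliers of an arbitrary rational map]\label{thmE}
Let $f$ be a non-exceptional rational map of degree $d\geq2$. There exist $\varsigma,\epsilon,C>0$ such that
\[
\biggl|\frac{P_n(I,S)}{d^n}-\frac{|S|}{\varsigma\sqrt{2\pi n}}\int_I e^{-y^2/(2\varsigma^2n)}\,\mathrm{d}y\biggr|\leq C\,\frac{|I|\,|S|}{n}
\]
for each $n\in\N$, each bounded interval $I$, and each arc $S$ with $|I|,|S|\geq e^{-\epsilon n}$. Here we require $S=\mathbb{S}^1$ if $J$ is contained in a circle. If $J$ is not contained in a circle, then also $\bigl|d^{-n}P_n(\R,S)-|S|\bigr|\leq Ce^{-\epsilon n}$ for all arcs $S$.
\end{thmx}

For hyperbolic maps, and windows that shrink subexponentially, the leading term was found in \cite{SS22}.

We comment on the proofs and their sources. We induce near a repelling periodic point and keep only well-contracting inverse branches. The nice couples of J.~Rivera-Letelier \cite{RL07} (see also \cite{Dob11}) can be built for this restricted family of branches, for every rational map. The cycles that the induced system misses are of two kinds. Those with many univalent points are controlled by a packing argument for a conformal measure. Those with few are controlled by the gap at infinity or, when their Lyapunov exponents are bounded below, by a coding that uses tempered radii in the spirit of Pesin theory.

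Our operator estimate follows the cone method of \cite{Dol98, Na05, OW17}. Versions for countably many branches appear in \cite{BV05, AGY06}, and doubling is avoided by a disintegration of the measure in \cite{BS23, ARW24}. We instead bound the probability that a random word seldom visits the cancellation sets. Recurrence estimates of this type were used for flows in \cite{TZ23, LPS23}. Non-integrability is derived from a theorem of J.~F.~Ritt, as in \cite{EvS11, JX23}. The passage from operators to counting follows \cite{Rue90, PoSh98}.

\subsection{Structure of the paper}

Sections~\ref{sctNotation} and~\ref{sctPrelim} contain notation and known results, and Section~\ref{sctAssumptions} fixes a normalization. The induced system is built in Section~\ref{sctInduced}. In Section~\ref{sctMissed} we estimate the cycles that it misses and prove Theorem~\ref{thmD}. Section~\ref{sctOperators} treats the transfer operators. The remaining theorems are proved in Section~\ref{sctProofs}.

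\section{Notation}\label{sctNotation}

We write $\N\coloneqq\{1,2,\dots\}$, and $\I$ for the imaginary unit. The spherical metric $\sigma$ has length element $2|\mathrm{d}z|/(1+|z|^2)$. We write $B(x,r)$ for spherical balls and $\diam_\sigma$ for spherical diameters. The norm of the derivative of a holomorphic map $g$ with respect to $\sigma$ is $g^\#$. Euclidean diameters are denoted by $\diam$, and $D(\rho)\coloneqq\{z\in\C:|z|<\rho\}$.

We put $\post f\coloneqq\bigcup_{n\in\N}f^n(\crit f)$, where $\crit f$ is the critical set, and $L\coloneqq\max\{e,\sup f^\#\}$. For a periodic point $x$, we let $(x_j)_{j\in\Z}$ be the periodic sequence with $x_0=x$ and $f(x_j)=x_{j+1}$.

An \emph{inverse branch of order $n\in\N$} on a connected open set is a holomorphic map $g$ with $f^n\circ g=\mathrm{id}$. We write $n_g\coloneqq n$. Inverse branches are injective, and two of them with the same order and the same domain are either equal or have disjoint images. We often write $\phi\psi$ for $\phi\circ\psi$.

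The letter $C$ stands for a positive constant that may change from line to line, and $a\asymp b$ means $C^{-1}b\leq a\leq Cb$.

\section{Preliminaries}\label{sctPrelim}

\subsection{Conformal measures and dimension}

A Borel probability measure $m$ with support $J$ is \emph{$(t,p)$-conformal} if
\[
m(g(E))=e^{-pn_g}\int_E(g^\#)^t\,\mathrm{d}m
\]
for each inverse branch $g$ and each Borel subset $E$ of its domain.

\begin{theorem}\label{thmKnown}
Let $f$ be a rational map of degree $d\geq2$.
\begin{enumerate}
\item[(i)] We have $\delta>0$, there is a $(\delta,0)$-conformal measure, and $\sum_{\tau\in\Orb(f)}|\lambda(\tau)|^{-t}=+\infty$ for $0<t<\delta$.
\item[(ii)] The measure of maximal entropy is $(0,\log d)$-conformal, and
\[
\limsup_{n\to+\infty}\frac1n\log\card\bigl\{\tau\in\Orb(f):|\tau|=n,\ |\lambda(\tau)|\geq d^{n/4}\bigr\}=\log d .
\]
Moreover, $\chi_f=\lim_{n\to+\infty} n^{-1}d^{-n}\sum_x\log|(f^n)'(x)|$, where $x$ runs over the repelling fixed points of $f^n$.
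\item[(iii)] If $f$ is topological Collet--Eckmann or geometrically finite, then $\delta$ is the Hausdorff dimension of $J$.
\end{enumerate}
\end{theorem}

For the measure in (i), see \cite{DU91} and \cite[Section~12.3]{PU10}. The divergence follows from Bowen's formula for a repeller of dimension greater than $t$. For the measure in (ii), see \cite{Ly83}. Ruelle's inequality gives $\chi_f\geq\frac12\log d$, so the growth rate follows from Katok's approximation by repellers \cite[Theorem~11.6.1]{PU10}. The formula for $\chi_f$ is proved in \cite{BDM08}. For (iii), see \cite{PRL07} and \cite{Mc00}.

\subsection{Inverse branches}

Fix two cycles of period at least $3$, and $r_*\in(0,1/2]$ so small that every ball of radius $2r_*$ misses one of them. The next lemma is classical.

\begin{lemma}\label{lmKoebe}
For each $r\in(0,r_*]$ there exist $K\geq1$ and a sequence $\epsilon_n\to0$ such that each inverse branch $g$ of order $n$ on a ball $B(y,2r)$ with $y\in J$ satisfies
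\[
\sup_{B(y,r)}g^\#\leq\min\{K,\epsilon_n\}\qquad\text{and}\qquad\sup_{B(y,r)}g^\#\leq K\inf_{B(y,r)}g^\# .
\]
\end{lemma}

\begin{proof}
Each such $g$ omits one of the two cycles, so the theorems of Montel and Koebe provide $K$. Suppose that branches of unbounded orders had a non-constant limit. Then a fixed open set meeting $J$ would be mapped into a ball of radius $2r$ by arbitrarily high iterates of $f$. This is impossible, since all high iterates of that set contain $J$.
\end{proof}

\subsection{Rigidity}

\begin{theorem}\label{thmRigid}
Let $f$ be a rational map of degree at least $2$.
\begin{enumerate}
\item[(i)] Let $\Psi$ be a meromorphic function on $\C$, locally injective at $0$, with $\Psi(\lambda z)=f^n(\Psi(z))$ for some $n\in\N$ and $|\lambda|>1$. If $\Psi$ has a non-zero period, then $f$ is exceptional.
\item[(ii)] If a non-empty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle.
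\item[(iii)] If $f$ is exceptional, then there is $a>1$ such that $|\lambda(\tau)|=a^{|\tau|}$ for all but finitely many cycles $\tau$.
\end{enumerate}
\end{theorem}

Statement (i) is Ritt's theorem \cite{Ri22} (see \cite[Lemma~2]{EvS11}), combined with the fact that $f$ is exceptional whenever $f^n$ is. For this fact and for (iii), see \cite{Mi06}. Statement (ii) is proved in \cite{EvS11}; see Corollary~1 there and the paragraph after it.

\section{The Assumptions}\label{sctAssumptions}

Our results are invariant under M\"obius conjugation. In the rest of the paper we use the following normalization.

\begin{assumptions}\quad
\begin{enumerate}
\item $f$ is a rational map of degree $d\geq2$, and $0$ is a repelling periodic point outside $\post f$.
\item On $V\coloneqq D(4)$ there is an inverse branch $h$ such that $h(0)=0$, $|h'|\leq1/100$, and $f^j(h(V))\cap V=\emptyset$ for $0<j<n_h$.
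\item If $J$ lies in a circle, then $J\subseteq\R\cup\{\infty\}$.
\end{enumerate}
\end{assumptions}

Every rational map of degree at least $2$ has a conjugate of this form. Indeed, Theorem~\ref{thmKnown}~(ii) gives infinitely many cycles with $|\lambda|>100$, and only finitely many cycles meet $\post f$. Move a point of a suitable cycle to $0$, and the circle containing $J$, if any, to the real line. Then conjugate by a large dilation.

\section{An induced system and its zeta function}\label{sctInduced}

\subsection{Construction}

Let $\phi$ be an inverse branch on $V$. Its \emph{truncations} are the inverse branches $f^j\circ\phi$ with $0\leq j<n_\phi$. We call $\phi$ \emph{admissible} if each truncation $\psi$ with $\psi(V)\cap V\neq\emptyset$ satisfies $\diam\psi(V)\leq1/10$. Let $\cA$ be the set of admissible branches. Note that $h\in\cA$. Comparing the two metrics on $D(5)$, we see that
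\begin{equation}\label{eqSmall}
E\cap V\neq\emptyset\ \text{ and }\ \diam_\sigma E\leq10^{-3}\quad\Longrightarrow\quad\diam E\leq1/10 .
\end{equation}

\begin{lemma}\label{lmAdm}\quad
\begin{enumerate}
\item[(i)] Truncations of admissible branches are admissible. If $\phi,\psi\in\cA$ and $\psi(V)\subseteq V$, then $\phi\psi\in\cA$.
\item[(ii)] Let $\phi,\psi\in\cA$ with $n_\phi<n_\psi$, and suppose that $\phi(a)=\psi(b)$ with $a,b\in D(3)$. Then $\psi=\phi\wt\psi$ for some $\wt\psi\in\cA$ with $\wt\psi(V)\subseteq V$ and $\wt\psi(b)=a$.
\item[(iii)] Let $y\in f^{-n}(0)$. For all large $k$ there is $\phi\in\cA$ of order $n+kn_h$ with $\phi(0)=y$, and $\diam_\sigma\phi(V)\to0$ as $k\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first claim is clear. A truncation of $\phi\psi$ is either a truncation of $\psi$, or has its image inside the image of a truncation of $\phi$.

(ii) The truncation $\wt\psi\coloneqq f^{n_\phi}\circ\psi$ sends $b$ to $a$, so its image lies in $D(3.1)$. The branches $\phi\wt\psi$ and $\psi$ have the same order and agree at $b$.

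(iii) Since $0\notin\post f$, there is an inverse branch $g$ of order $n$ near $0$ with $g(0)=y$. For large $k$, the branch $gh^k$ is defined on $V$. It is admissible by (i) and (\ref{eqSmall}).
\end{proof}

The next lemma adapts the construction of nice couples in \cite{RL07}.

\begin{lemma}\label{lmNice}
There are open sets $D(1)\subseteq U\subseteq D(1.1)$ and $D(2)\subseteq W\subseteq D(2.1)$ such that for each $\phi\in\cA$, either $\phi(W)\cap U=\emptyset$ or $\phi(W)\subseteq U$.
\end{lemma}

\begin{proof}
Put $W_0\coloneqq D(2)$ and
\[
W_{k+1}\coloneqq W_0\cup\bigcup\{\phi(W_k):\phi\in\cA,\ \phi(W_k)\cap W_0\neq\emptyset\}.
\]
These open sets increase and lie in $D(2.1)$. Let $W$ be their union. By construction, $\phi(W)\subseteq W$ whenever $\phi\in\cA$ and $\phi(W)$ meets $W_0$.

We show by induction on $k+l$ that if $\phi\in\cA$ and $\phi(W_k)$ meets $W_l$, then $\phi(W)\subseteq W$. We may assume that $\phi(W_k)$ misses $W_0$. Then $l\geq1$, and $\phi(W_k)$ meets $\psi(W_{l-1})$ for some $\psi\in\cA$ such that $\psi(W)$ meets $W_0$. In particular, $\psi(W)\subseteq W$. If $n_\phi=n_\psi$, then $\phi=\psi$ and we are done. Otherwise Lemma~\ref{lmAdm}~(ii) leaves two cases.
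\begin{itemize}
\item $\phi=\psi\wt\phi$, where $\wt\phi(W_k)$ meets $W_{l-1}$. By induction $\wt\phi(W)\subseteq W$, so $\phi(W)\subseteq\psi(W)\subseteq W$.
\item $\psi=\phi\wt\psi$, where $\wt\psi(W_{l-1})$ meets $W_k$. By induction $\psi(W)\subseteq\phi(W)$. So $\phi(W)$ meets $W_0$, and $\phi(W)\subseteq W$.
\end{itemize}
This completes the induction. By Lemma~\ref{lmAdm}~(ii) again, any two of the sets $\phi(W)$, $\phi\in\cA$, are nested or disjoint. Hence the union $U$ of $D(1)$ and all the sets $\phi(W)$ that meet $D(1)$ has the required property.
\end{proof}

Put $X\coloneqq\overline{D(2)}$ and $\cS\coloneqq\{\phi\in\cA:\phi(W)\subseteq U\}$. Each $w\in\cS$ maps $V$ into $D(1.2)$, so $\cS$ is a semigroup. Let $\cE$ be the set of elements of $\cS$ that are not products of two elements of $\cS$, and let $\cE^k$ be the set of products of $k$ elements of $\cE$. We refer to the elements of $\cE$ as letters and to those of $\cS$ as words.

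\begin{prop}\label{propIFS}\quad
\begin{enumerate}
\item[(i)] The semigroup $\cS$ is free on $\cE$, and $h\in\cE$. For each $k$, the sets $w(U)$, $w\in\cE^k$, are pairwise disjoint.
\item[(ii)] Each $w\in\cE^k$ satisfies $|w'|\leq20^{-k}$ on $X$ and has a unique fixed point $x_w$, which lies in $U$. There is an absolute constant $C_0\geq1$ such that $|w''/w'|\leq C_0$ and $\bigl|\log|w'/w'(0)|\bigr|\leq C_0$ on $D(3)$.
\item[(iii)] The set $\Gamma\coloneqq\{w(0):w\in\cS\}$ is a dense subset of $J\cap U$, and $\gcd\{n_\phi:\phi\in\cE\}=1$.
\end{enumerate}
\end{prop}

\begin{proof}
By induction on the order, $\cE$ generates $\cS$. Suppose that $\phi,\psi\in\cE$, $n_\phi<n_\psi$, and $\phi(U)$ meets $\psi(U)$. By Lemmas~\ref{lmAdm}~(ii) and~\ref{lmNice}, $\psi=\phi\wt\psi$ with $\wt\psi\in\cS$, a contradiction. So distinct letters map $U$ onto disjoint subsets of $U$. This gives freeness and disjointness. No proper truncation of $h$ lies in $\cS$, so $h\in\cE$.

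Statement (ii) follows from Cauchy's estimate, the contraction principle, and Koebe's theorem.

By Lemmas~\ref{lmAdm}~(iii) and~\ref{lmNice}, $\Gamma$ contains every iterated preimage of $0$ in $U$, so it is dense in $J\cap U$. For large $n$, the set $U$ meets both $f^{-n}(0)$ and $f^{-n-1}(0)$. The same lemmas then give two words whose orders differ by $1$.
\end{proof}

\subsection{Periodic orbits}

A periodic point $x$ is a \emph{return point} if $x\in U$ and, for each $k\in\N$, some admissible branch of order $k$ sends $x$ to $x_{-k}$. Let $R(\tau)$ be the number of return points of a cycle $\tau$.

\begin{lemma}\label{lmCoding}
For each $n\in\N$, the map $w\mapsto x_w$ is a bijection from $\{w\in\cS:n_w=n\}$ onto the set of return points fixed by $f^n$. If $w\in\cE^k$, then $f^j(x_w)$ is a return point for exactly $k$ values of $j\in\{0,\dots,n_w-1\}$. In particular, $\phi\mapsto(\text{orbit of }x_\phi)$ is a bijection from $\cE$ onto $\{\tau\in\Orb(f):R(\tau)=1\}$, under which $|\tau|=n_\phi$ and $\lambda(\tau)=1/\phi'(x_\phi)$.
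\end{lemma}

\begin{proof}
The truncations of the powers of $w$ show that $x_w$ is a return point. Conversely, an admissible branch that fixes a point of $U$ lies in $\cS$ by Lemma~\ref{lmNice}. It is determined by that point and its order.

Let $x=x_w$ and $0<j<n_w$. If $w=w_1w_2$ with $w_1,w_2\in\cS$ and $n_{w_1}=j$, then $x_j=x_{w_2w_1}$ is a return point. Conversely, let $x_j$ be a return point. Take $w_1,w_2\in\cA$ of orders $j$ and $n_w-j$ with $w_1(x_j)=x$ and $w_2(x)=x_j$. Then $w_1,w_2\in\cS$ and $w=w_1w_2$. The count now follows from freeness.
\end{proof}

For $z,s\in\C$, $\ell\in\Z$, and $w\in\cS$, define
\[
\omega_w\coloneqq z^{n_w}|w'|^s\Bigl(\frac{w'}{|w'|}\Bigr)^{-\ell},\qquad
\cZ_k(z,s,\ell)\coloneqq\sum_{w\in\cE^k}\omega_w(x_w),\qquad
Z_n(s,\ell)\coloneqq\sum_x|\lambda_x|^{-s}\Bigl(\frac{\lambda_x}{|\lambda_x|}\Bigr)^{\ell}.
\]
In the last sum, $x$ runs over the fixed points of $f^n$ whose orbit contains a return point, and $\lambda_x\coloneqq(f^n)'(x)$. Distribute the term of each $x$ equally among the $j\in\{0,\dots,n-1\}$ for which $x_j$ is a return point. Lemma~\ref{lmCoding} then gives the following identities of formal power series in $z$:
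\begin{equation}\label{eqZeta}
\sum_{k=1}^{+\infty}\frac{\cZ_k(z,s,\ell)}{k}=\sum_{n=1}^{+\infty}\frac{z^n}{n}Z_n(s,\ell)=-\sum_{R(\tau)\geq1}\log\bigl(1-z^{|\tau|}\hol(\tau)^\ell|\lambda(\tau)|^{-s}\bigr).
\end{equation}
They hold numerically whenever $\sum_k\cZ_k(|z|,\Re(s),0)/k<+\infty$.

\section{Cycles with at most one return point}\label{sctMissed}

The cycles with $R(\tau)=0$ are absent from (\ref{eqZeta}), and those with $R(\tau)=1$ correspond to the letters. So one estimate bounds both the missing cycles and the tail of the induced system.

\subsection{Cycles with many univalent points}

\begin{prop}\label{propMany}
Suppose that there is a $(t,p)$-conformal measure $m$, where $t\geq0$. For each $r\in(0,r_*]$ there is $n_0\in\N$ such that for all $k\in\N$,
\[
\sum_{\tau:\ R(\tau)\leq1,\ N_r(\tau)\geq kn_0}e^{-p|\tau|}|\lambda(\tau)|^{-t}\leq2^{-k}.
\]
\end{prop}

\begin{proof}
Let $K$ and $\epsilon_n$ be given by Lemma~\ref{lmKoebe}, and fix $n_1\in\N$ with $\epsilon_n\leq10^{-3}$ for $n\geq n_1$. The set $f^{-n}(0)$ is $r/10$-dense in $J$ for large $n$. So Lemma~\ref{lmAdm}~(iii) gives a finite set $\cB\subseteq\cA$ of branches of one order $n_2$, and for each $y\in J$ a choice of $\beta_y\in\cB$, such that
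\[
\sigma(y,\beta_y(0))\leq r/10\qquad\text{and}\qquad\diam_\sigma\beta_y(V)\leq10^{-3}rK^{-2}.
\]

Let $x$ be a repelling periodic point and let $x_j$ be $r$-univalent. For $i<j$, let $g_{i,j}$ be the inverse branch of order $j-i$ on $B(x_j,2r)$ with $g_{i,j}(x_j)=x_i$, and put $\phi_{i,j}\coloneqq g_{i,j}\circ\beta_{x_j}$. Then $\diam_\sigma\phi_{i,j}(V)\leq10^{-3}r/K$ for all $i<j$. By (\ref{eqSmall}), these branches are admissible.

Let $\cH$ be the set of all branches $\phi_{i,j}$ that arise from some $x$ and some $i<j$ such that $x_i$ and $x_j$ are $r$-univalent, and $x_l$ is a return point for at most one $l$ with $i<l<j$. Put $D\coloneqq D(1/2)$.

\smallskip
\emph{Claim.} No point lies in more than $n_1+n_2+1$ of the sets $\phi(D)$, $\phi\in\cH$.
\smallskip

Let $y\in\phi(D)\cap\psi(D)$, where $\phi,\psi\in\cH$ and $l\coloneqq n_\phi\leq n_\psi-n_1-n_2$. Write $\psi=\phi_{0,j}$ for a point $x$ as in the definition of $\cH$. Then $0<l\leq j-n_1$. The connected open set $B\coloneqq g_{l,j}(B(x_j,r))$ has spherical diameter at most $10^{-3}$, and it contains both $x_l$ and $f^l(y)\in D$. Hence $B\subseteq D(1)\subseteq U$.

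On $B$, the maps $\phi$ and $g_{0,j}\circ f^{j-l}$ are inverse branches of order $l$ that agree at $f^l(y)$. So $\phi(x_l)=x_0$, and therefore $\phi(V)\subseteq B(x_0,r)$. As $x_0$ is $r$-univalent, the branch $g_{i,0}\circ\phi$ is defined for each $i<0$, and its image has spherical diameter at most $10^{-3}$. It is thus admissible, and it sends $x_l$ to $x_i$. Together with the truncations of $\phi$, these branches show that $x_l$ is a return point.

For a given $\psi$, this leaves at most one value of $l$. Since distinct branches of equal order have disjoint images, the claim follows.

\smallskip
The claim gives $\sum_{\phi\in\cH}m(\phi(D))<+\infty$. Each $\beta(D)$ with $\beta\in\cB$ has positive measure. So by conformality and Lemma~\ref{lmKoebe} there is $C_*$, independent of $x$, $i$, and $j$, with
\begin{equation}\label{eqWeight}
e^{-p(j-i)}g_{i,j}^\#(x_j)^t\leq C_*\,m(\phi_{i,j}(D)).
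\end{equation}
Choose $n_0\geq n_1$ so large that $C_*\sum_{\phi\in\cH,\,n_\phi\geq n_0}m(\phi(D))\leq1/2$.

Let $R(\tau)\leq1$ and $N_r(\tau)\geq kn_0$. We can pick $x\in\tau$ and $0=j_0<j_1<\dots<j_k=|\tau|$ such that each $x_{j_a}$ is $r$-univalent and $j_a-j_{a-1}\geq n_0$. The branches $\phi_{j_{a-1},j_a}$, $1\leq a\leq k$, belong to $\cH$ and have order at least $n_0$.

This $k$-tuple determines $\tau$. Indeed, its $a$-th entry determines its truncation $\beta_{x_{j_a}}$, hence the ball $B_a\coloneqq B(\beta_{x_{j_a}}(0),r/2)$, and hence the restriction of $g_{j_{a-1},j_a}$ to $B_a$. This restriction is a contraction into $B_{a-1}$, where $B_0\coloneqq B_k$. The point $x$ is the unique fixed point of the composition of these $k$ contractions.

Finally, multiply (\ref{eqWeight}) over the $k$ segments and sum over all $k$-tuples.
\end{proof}

\subsection{Cycles with few univalent points}

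\begin{prop}\label{propFew}
For all $\chi,\epsilon>0$ there exist $r\in(0,r_*]$ and $\eta>0$ such that
\[
\card\bigl\{\tau\in\Orb(f):|\tau|=n,\ |\lambda(\tau)|\geq e^{\chi n},\ N_r(\tau)\leq\eta n\bigr\}=\bigO(e^{\epsilon n}).
\]
\end{prop}

\begin{proof}
In this proof, $C$ depends only on $f$. Put $\Delta(y)\coloneqq\sigma(y,\crit f)$. The local normal form at the critical points gives $f^\#\leq C\Delta$, and a constant $c_0\in(0,1/4]$ with the following property. For $\gamma\in(0,1]$ and $y\notin\crit f$, the map $f$ is injective on $B(y,c_0\gamma\Delta(y))$, and $e^{-\gamma}\leq f^\#/f^\#(y)\leq e^\gamma$ on this ball.

Fix a large integer $M>2/\chi$, and put $\gamma\coloneqq1/M$ and $\eta\coloneqq M^{-2}$. An orbit in $J$ meets each critical point at most once. So the local degree of any iterate at a point of $J$ is at most $d_*\coloneqq2^{2d-2}$. By compactness there is $r\in(0,r_*]$ such that $f,\dots,f^M$ are at most $d_*$-to-one on each ball of radius $4r$ that meets $J$.

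\smallskip
\emph{Step 1: radii.} Let $\tau$ be one of the cycles to be counted, and let $x\in\tau$. Put
\[
r_j\coloneqq\inf_{k\geq0}\ c_0\gamma\,\Delta(x_{j-k})\,e^{-2\gamma k}\,(f^k)^\#(x_{j-k}),\qquad j\in\Z.
\]
Since $|\lambda(\tau)|>e^{2\gamma n}$, the infimum is attained. So $0<r_j<1$, the sequence has period $n$, and
\begin{equation}\label{eqRec}
r_{j+1}=\min\bigl\{c_0\gamma\Delta(x_{j+1}),\ e^{-2\gamma}f^\#(x_j)\,r_j\bigr\}.
\end{equation}
The map $f$ sends $B(x_j,r_j)$ injectively onto a set containing $B(x_{j+1},r_{j+1})$. On the latter ball its inverse has Lipschitz constant at most $e^{\gamma}/f^\#(x_j)\leq e^{-\gamma}r_j/r_{j+1}$. By composition we get, for $i<j$, inverse branches
\begin{equation}\label{eqBranch}
g_{i,j}\colon B(x_j,r_j)\to B(x_i,r_i),\qquad g_{i,j}(x_j)=x_i,\qquad \Lip(g_{i,j})\leq e^{-\gamma}r_i/r_j .
\end{equation}
In particular, $x_j$ is $r$-univalent if $r_j\geq2r$.

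Call $j$ a \emph{cut time} if $r_j=c_0\gamma\Delta(x_j)$. Cut times exist, since otherwise (\ref{eqRec}) would give $r_n>r_0$. We choose $x\in\tau$ so that $0$ is a cut time.

\smallskip
\emph{Step 2: a code for $\tau$.} For each $k\in\N$, fix a maximal $e^{-k}/50$-separated subset $Q_k$ of the sphere. The \emph{level} at time $j$ is $k_j\coloneqq\lceil-\log r_j\rceil$. The \emph{center} at time $j$ is a point $q_j\in Q_{k_j}$ within $e^{-k_j}/50$ of $x_j$.

Put $b\coloneqq\lceil n/M\rceil$ and $i_a\coloneqq\min\{aM,n\}$ for $0\leq a\leq b$. For $1\leq a\leq b$, let $j_a$ be the last cut time in $(i_{a-1},i_a]$, and let $j_a\coloneqq i_{a-1}$ if there is none. The \emph{code} of $\tau$ consists of:
\begin{enumerate}
\item[(a)] the times $j_1,\dots,j_b$;
\item[(b)] the levels at the times $i_0\leq j_1\leq i_1\leq\dots\leq j_b\leq i_b$;
\item[(c)] the centers at the same times;
\item[(d)] the set of all $a$ with $r_{i_{a-1}}\geq2r$, and the points $y_a\coloneqq g_{i_{a-1},i_a}(q_{i_a})$ for $1\leq a\leq b$.
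\end{enumerate}

Suppose that $x$ and $\wt x$ have the same code. The ball $B(q_{i_a},e^{-k_{i_a}}/2)$ contains $x_{i_a}$ and $\wt x_{i_a}$. It lies in the domain of the branch $g_{i_{a-1},i_a}$ of $x$ and in the domain of that of $\wt x$. The two branches agree at $q_{i_a}$, hence on the ball. By (\ref{eqBranch}),
\[
\sigma(x_{i_{a-1}},\wt x_{i_{a-1}})/r_{i_{a-1}}\leq e^{-\gamma}\sigma(x_{i_a},\wt x_{i_a})/r_{i_a}.
\]
Going once around the cycle gives $x=\wt x$. So it suffices to count codes.

\smallskip
\emph{Step 3: the number of codes.} There are at most $(M+1)^b$ choices for (a).

For (b), note that $C\Delta(x_0)\geq f^\#(x_0)\geq L^{-n}$. As $0$ is a cut time, $k_0\leq CMn$. By (\ref{eqRec}), $r_{j+1}\leq Lr_j$. So from one listed time to the next, the level drops by at most $M'\coloneqq\lceil M\log L\rceil+1$. The $2b$ increments have sum $0$. Adding $M'$ to each gives $2b$ non-negative integers with sum $2bM'$. The number of choices for (b) is therefore at most
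\[
CMn\binom{2b(M'+1)}{2b}\leq CMn\,(CM)^{2b}.
\]

For (c), first let $j$ be a cut time. Then $q_j$ lies within $CMe^{-k_j}$ of $\crit f$, which leaves at most $CM^2$ choices. This covers $q_0$, and $q_{j_a}$ whenever $j_a\neq i_{a-1}$. Next, there is no cut time in $(j_a,i_a]$. By (\ref{eqRec}) and induction on $j\in[j_a,i_a]$,
\[
\sigma\bigl(x_j,f^{j-j_a}(q_{j_a})\bigr)\leq\tfrac1{50}e^{3\gamma(j-j_a)}r_j<r_j .
\]
So $q_{i_a}$ lies within $3e^{-k_{i_a}}$ of $f^{i_a-j_a}(q_{j_a})$, which leaves at most $C$ choices. In all, there are at most $(CM^2)^{b+1}$ choices for (c).

For (d), there are at most $2^b$ sets of indices, and the set that occurs has at most $\eta n$ elements. The point $y_a$ is a preimage of $q_{i_a}$ under $f^{i_a-i_{a-1}}$, so it has at most $d^M$ possible values. If $r_{i_{a-1}}<2r$, then $y_a\in B(q_{i_{a-1}},4r)$, and it has at most $d_*$ possible values. This gives at most $(2d_*)^bd^{M\eta n}\leq C^b$ choices.

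The number of codes is thus at most $n(CM^5)^{b+1}$. This is $\bigO(e^{\epsilon n})$ if $M$ is large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thmD}}

Let $f$ be topological Collet--Eckmann with constant $\chi$, and let $t>0$. Take $r$ and $\eta$ from Proposition~\ref{propFew} with $\epsilon\coloneqq t\chi/2$. Since $\log|\lambda(\tau)|\leq|\tau|\log L$, the series (\ref{eqGap}) converges with $\eta/\log L$ in place of $\eta$. Hence $\delta_\infty=0$.

Now let $f$ be geometrically finite. Then $\Omega\coloneqq J\cap\overline{\post f}$ is finite and forward invariant, and its periodic points are repelling or parabolic (see \cite{Mc00}). Choose $q\in\N$ such that for each $a\in f^{-1}(\Omega)$, the point $p\coloneqq f^q(a)$ is fixed by $f^q$, with multiplier $1$ if it is parabolic. Let $m_a$ be the local degree of $f^q$ at $a$, and let $h_p$ be the local inverse of $f^q$ at $p$. Let $O$ be the open $\rho$-neighborhood of $\Omega$, where $\rho>0$ is small.

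We recall the local dynamics at $p$; for the parabolic case, see \cite[Section~8]{ADU93}. No point of $J\setminus\{p\}$ stays in $B(p,\rho)$ under all iterates of $f^q$. Moreover, uniformly in $k\in\N$ and in $y\in J$ with $\rho L^{-q}\leq\sigma(y,p)\leq\rho$,
\begin{equation}\label{eqLocal}
\begin{aligned}
&\sigma(h_p^k(y),p)\asymp(h_p^k)^\#(y)\asymp|\mu|^{-k}&&\text{if $p$ is repelling with multiplier $\mu$ under $f^q$},\\
&\sigma(h_p^k(y),p)\asymp k^{-1/\nu},\quad(h_p^k)^\#(y)\asymp k^{-1-1/\nu}&&\text{if $p$ is parabolic with $\nu$ attracting petals}.
\end{aligned}
\end{equation}

Choose $r\in(0,r_*]$ such that $B(y,2r)$ misses $\post f$ for all $y\in J\setminus O$. Then every repelling periodic point outside $O$ is $r$-univalent. By Lemma~\ref{lmKoebe}, we can cover $J\setminus O$ by finitely many balls of radius at most $r$, centered in $J\setminus O$, whose images under all inverse branches have diameter less than $\min\{\rho,r\}$.

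An \emph{excursion} of length $n$ is an orbit segment $x,f(x),\dots,f^n(x)$ in $J$ that lies in $O$ except for its two ends, which lie outside $O$. Choose a ball $B$ of the cover that contains $f^n(x)$. The inverse branch of order $n$ on $B$ that sends $f^n(x)$ to $x$ is an \emph{excursion branch}. We claim that
\begin{equation}\label{eqExc}
A\coloneqq\sum_{g}\sup(g^\#)^t<+\infty\qquad\text{for some }t\in(0,\delta),
\end{equation}
where $g$ runs over the excursion branches.

Consider an excursion of length $n>2q$. As $\rho$ is small, $x$ is close to a point $a\in f^{-1}(\Omega)$, and $f^j(x)\in B(f^j(a),\rho)$ for $0<j<n$. Thus $f^j(g(B))\subseteq B(f^j(a),2\rho)$ for these $j$. For $j\geq q$, the map $f$ is injective on $B(f^j(a),2\rho)$. So there are at most $d^q$ excursion branches with given $n$, $a$, and $B$.

Write $n=(k+1)q+l$ with $1\leq l\leq q$, and put $y\coloneqq f^{(k+1)q}(x)$. Then $f^q(x)=h_p^k(y)$, and (\ref{eqLocal}) applies to $y$ because $f^l(y)\notin O$. Since $(f^q)^\#(x)\asymp\sigma(f^q(x),p)^{1-1/m_a}$, Lemma~\ref{lmKoebe} gives
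\[
g^\#\asymp|\mu|^{-k/m_a}\qquad\text{or}\qquad g^\#\asymp k^{-1-1/(\nu m_a)}
\]
in the repelling and the parabolic case, respectively.

In the parabolic case, take a small disk centered on $J$ in a repelling petal of $p$, whose images under the iterates $h_p^k$ are pairwise disjoint. Their preimages near $a$ under $f^q$ are disjoint as well. By the same computation, a $(\delta,0)$-conformal measure gives them masses comparable to $k^{-\delta(1+1/(\nu m_a))}$. Hence $\delta(1+1/(\nu m_a))>1$. These finitely many strict inequalities persist for some $t<\delta$, which proves (\ref{eqExc}).

A cycle $\tau\not\subseteq\Omega$ has $k$ points outside $O$, where $1\leq k\leq N_r(\tau)$. They divide $\tau$ into $k$ excursions, which give a $k$-tuple of excursion branches. Each of these extends to the concentric ball of radius $2r$, so by the choice of the cover they can be composed. If two cycles have the same tuple, then their base points are fixed by the same inverse branch of order $|\tau|$ on one ball of the cover. By Lemma~\ref{lmKoebe} this branch is a contraction when $|\tau|$ is large, and then the cycles coincide.

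After discarding finitely many cycles, we conclude that the sum of $|\lambda(\tau)|^{-t}$ over the cycles with $k$ excursions is at most $A^k$. If $N_r(\tau)\leq\eta\log|\lambda(\tau)|$, then $|\lambda(\tau)|\geq e^{k/\eta}$. So for $t<t'<\delta$, the series (\ref{eqGap}) with exponent $t'$ is bounded by $C+\sum_kA^ke^{-(t'-t)k/\eta}$. This is finite for small $\eta$. \qed

\section{Transfer operators and non-local integrability}\label{sctOperators}

\subsection{Transfer operators and periodic points}

Let $\Lip(X)$ be the algebra of complex Lipschitz functions on $X$, with norm $\|u\|\coloneqq\|u\|_\infty+\Lip(u)$. We write $|\nabla u|$ for the pointwise Lipschitz constant of $u$. Since $X$ is convex, $\Lip(u)=\sup|\nabla u|$.

For the statements on operators in this section, we suppose that $z_*>0$ and $t_*\in\R$ satisfy
\begin{equation}\label{eqTail}
\sum_{\phi\in\cE}z_*^{n_\phi}|\phi'(0)|^{t_*}<+\infty ,
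\end{equation}
and we consider parameters with $0<|z|\leq z_*$ and $t\coloneqq\Re(s)>t_*$. The \emph{frequency} is $\xi\coloneqq\Im(s)+\I\ell$. Constants in this subsection depend only on an upper bound for $|t|$. Define
\[
\cL u=\cL_{z,s,\ell}\,u\coloneqq\sum_{\phi\in\cE}\omega_\phi\cdot u\circ\phi,\qquad\text{so that}\qquad\cL^ku=\sum_{w\in\cE^k}\omega_w\cdot u\circ w .
\]
By Proposition~\ref{propIFS}~(ii), $\|\omega_w\|\leq C(1+|\xi|)|\omega_w(0)|$. So $\cL$ is bounded on $\Lip(X)$. It is holomorphic in $s$, and in $(z,s)$ for $|z|<z_*$.

The positive functions $u$ with $u(0)=1$ and $|\nabla u|\leq2C_0|t|u$ form a convex set that is compact in the uniform norm. The map $u\mapsto\cL_{|z|,t,0}u/(\cL_{|z|,t,0}u)(0)$ preserves it. By Schauder's theorem, this set contains an eigenfunction $\varphi$ of $\cL_{|z|,t,0}$, with an eigenvalue $\Lambda=\Lambda(|z|,t)>0$. Consequently,
\begin{equation}\label{eqLambda}
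\sum_{w\in\cE^k}|z|^{n_w}|w'(0)|^t\asymp\Lambda^k,\qquad|\cZ_k|\leq C\Lambda^k,\qquad\sum_{w\in\cE^k}\|\omega_w\|\leq C(1+|\xi|)\Lambda^k .
\end{equation}
The first relation shows that $\log\Lambda$ is a convex function of $(\log|z|,t)$. So $\Lambda$ is continuous in $t$, and jointly continuous for $|z|<z_*$.

For $w\in\cE^k$, put
\[
p_w\coloneqq\frac{|\omega_w|\cdot\varphi\circ w}{\Lambda^k\varphi},\qquad\theta_w\coloneqq n_w\arg z+\Re(\xi\log w'),
\]
with any holomorphic branch of the logarithm. The operator $\cM u\coloneqq\cL(\varphi u)/(\Lambda\varphi)$ satisfies
\[
\cM^ku=\sum_{w\in\cE^k}p_we^{\I\theta_w}\,u\circ w,\qquad\sum_{w\in\cE^k}p_w=1,\qquad p_{vw}=(p_v\circ w)\,p_w .
\]
There is $C_1\geq1$ such that $|\nabla\log p_w|\leq C_1$ and $|\nabla\theta_w|\leq C_1|\xi|$ for all $w\in\cS$. Therefore
\begin{equation}\label{eqLY}
\|\cM^ku\|_\infty\leq\|u\|_\infty,\qquad\Lip(\cM^ku)\leq C_1(1+|\xi|)\|u\|_\infty+20^{-k}\Lip(u).
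\end{equation}

The next lemma is a form of Ruelle's telescoping argument \cite{Rue90}.

\begin{lemma}\label{lmTrace}
Suppose that either $\Pi=0$ and $\mu=0$, or $\Pi$ is a bounded projection of rank one with $\Pi\cL=\cL\Pi=\mu\Pi$. Then for $k\in\N$,
\[
|\cZ_k-\mu^k|\leq C(1+|\xi|)\biggl(\|\Pi\|\Bigl(\frac{\Lambda}{20}\Bigr)^k+\sum_{j=0}^k\bigl\|(1-\Pi)\cL^{k-j}\bigr\|\Bigl(\frac{\Lambda}{20}\Bigr)^j\biggr).
\]
\end{lemma}

\begin{proof}
For $v\in\cE^j$, let $x_v^-$ be the fixed point of the word formed by the first $j-1$ letters of $v$, with $x_v^-\coloneqq0$ if $j=1$. Then $|x_v-x_v^-|\leq80\cdot20^{-j}$. We have $\sum_{w\in\cE^{k-j}}\omega_{vw}=\cL^{k-j}\omega_v$. Put $u_v\coloneqq(1-\Pi)\cL^{k-j}\omega_v$. Telescoping along the prefixes of each word gives
\[
\sum_{w\in\cE^k}\bigl((1-\Pi)\omega_w\bigr)(x_w)=\bigl((1-\Pi)\cL^k1\bigr)(0)+\sum_{j=1}^k\sum_{v\in\cE^j}\bigl(u_v(x_v)-u_v(x_v^-)\bigr).
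\]
By (\ref{eqLambda}), this satisfies the stated bound.

If $\Pi\neq0$, write $\Pi u=\nu(u)u_0$ with $\|u_0\|=1$ and $\nu(u_0)=1$. Then $\mu^k=\nu(\cL^ku_0)$, so
\[
\mu^k-\sum_{w\in\cE^k}(\Pi\omega_w)(x_w)=\sum_{w\in\cE^k}\nu\bigl(\omega_w\cdot(u_0\circ w-u_0(x_w))\bigr).
\]
Since $\|\nu\|=\|\Pi\|$ and $\|u_0\circ w-u_0(x_w)\|\leq5\cdot20^{-k}$, the lemma follows from (\ref{eqLambda}).
\end{proof}

Together with the perturbation theory of isolated eigenvalues, this gives the following.

\begin{cor}\label{corLow}
Let $\vartheta\in[1/4,1)$ and $\ell=0$, and consider a parameter near which $\Lambda\leq3$. If the spectrum of $\cL$ at this parameter lies in $D(\vartheta)$, then $\cZ_k=\bigO(\vartheta^k)$ uniformly nearby. If it lies in $D(\vartheta)$ apart from one algebraically simple eigenvalue $\mu$ with $|\mu|>\vartheta$, then $\mu$ continues holomorphically and $\cZ_k=\mu^k+\bigO(\vartheta^k)$ uniformly nearby.
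\end{cor}

\subsection{Non-local integrability}

The next lemma combines the non-integrability of the derivative cocycle with the non-concentration of $J$ near curves.

\begin{lemma}\label{lmNLI}
Suppose that $f$ is not exceptional. There is $c_*>0$ such that for each large $N$ there are $w_+,w_-\in\cE^N$ and a finite set $\cV\subseteq\cE^N$ with the following property. Let $H\coloneqq\log(w_+'/w_-')$. For each $w\in\cS$ and each frequency $\xi\neq0$ with $\ell$ permitted, there are $v_1,v_2\in\cV$ such that
\[
\bigl|\Re\bigl(\xi(H(y_1)-H(y_2))\bigr)\bigr|\geq c_*|\xi|\,|w'(0)|\qquad\text{for all }y_1\in wv_1(X),\ y_2\in wv_2(X).
\]
\end{lemma}

\begin{proof}
Write $\cN(g)\coloneqq g''/g'$ and $\lambda\coloneqq1/h'(0)$. The K\oe nigs function $\Phi\coloneqq\lim_k\lambda^kh^k$ is univalent on $V$. Its inverse extends to a meromorphic function $\Psi$ on $\C$ with $\Psi(\lambda y)=f^{n_h}(\Psi(y))$. By Proposition~\ref{propIFS}, there is a letter $\phi\neq h$, and $\phi(0)\neq0$.

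We claim that $\cN(\Phi\circ\phi)\not\equiv\cN(\Phi)$. Otherwise $\Phi\circ\phi=A\circ\Phi$ for an affine map $A$ with $A(0)\neq0$. Write $A^{-1}(y)=ay+b$, so that $b\neq0$. By analytic continuation, $\Psi(ay+b)=f^{n_\phi}(\Psi(y))$ on $\C$. Hence
\[
\Psi(\lambda ay+\lambda b)=f^{n_h+n_\phi}(\Psi(y))=\Psi(\lambda ay+b).
\]
So $\Psi$ has the period $(\lambda-1)b\neq0$, contrary to Theorem~\ref{thmRigid}~(i).

The set $\Gamma$ is infinite and relatively compact in $V$. So it contains a point $v(0)$, $v\in\cS$, at which $\cN(\Phi\circ\phi)-\cN(\Phi)$ does not vanish. For large $j$, this function has no zero on $\overline{\psi(V)}$, where $\psi\coloneqq vh^j$. Fix such a $\psi$, and put $w_+\coloneqq h^k\phi\psi$ and $w_-\coloneqq h^{k+1}\psi$, with $k$ chosen so that both lie in $\cE^N$. Then
\[
H'=\bigl(\cN(h^k\phi)-\cN(h^{k+1})\bigr)\circ\psi\cdot\psi'\ \longrightarrow\ \bigl(\cN(\Phi\circ\phi)-\cN(\Phi)\bigr)\circ\psi\cdot\psi'
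\]
uniformly on $D(3)$ as $N\to+\infty$. So $|H'|\asymp1$ on $D(3)$, uniformly in large $N$.

If $J$ lies in a circle, then each word maps $J\cap V$ into $\R$, and is therefore real on the real axis. In this case $\xi$ is real as well. Consequently there is $c>0$, independent of $N$, $w$, and $\xi$, such that
\[
F\coloneqq\frac{\xi\,(H\circ w-H(w(0)))}{|\xi|\,|w'(0)|}
\]
belongs to the following compact family $\mathcal{F}$. It consists of the holomorphic functions on $D(3)$ with $F(0)=0$ and $c\leq|F'|\leq1/c$, which are also required to be real on the real axis if $J$ lies in a circle.

For no $F\in\mathcal{F}$ is $\Re(F)$ constant on $\Gamma$. Otherwise it would be constant on $J\cap U$, so near $0$ the set $J$ would lie in an analytic arc. By Theorem~\ref{thmRigid}~(ii), $J$ would lie in a circle. But then $F$ is real and injective on $(-3,3)$, a contradiction.

By compactness there are a finite set $\Gamma_0\subseteq\Gamma$ and $c_*>0$ such that the oscillation of $\Re(F)$ on $\Gamma_0$ is at least $2c_*$ for all $F\in\mathcal{F}$. Since $h(0)=0$, each point of $\Gamma_0$ lies in $v(X)$ for some $v\in\cE^N$. Let $\cV$ contain one such word for each point. As $\diam v(X)\leq4\cdot20^{-N}$, the lemma follows for large $N$.
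\end{proof}

\subsection{A Dolgopyat estimate without doubling}

\begin{prop}\label{propDolgopyat}
Suppose that $f$ is not exceptional and that (\ref{eqTail}) holds. Let $\cK\subseteq(0,z_*]\times(t_*,+\infty)$ be compact, and let $\xi_0>0$. There exist $C>0$ and $\vartheta\in(0,1)$ such that
\[
|\cZ_k(z,s,\ell)|\leq C(1+|\xi|)\bigl(\vartheta\Lambda(|z|,t)\bigr)^k
\]
for all $k\in\N$, whenever $(|z|,t)\in\cK$, $|\xi|\geq\xi_0$, and $\ell$ is permitted.
\end{prop}

\begin{proof}
All constants below are uniform in these parameters. Note that $\Lambda\asymp1$ on $\cK$.

\smallskip
\emph{Step 1: an invariant cone.} Put $A\coloneqq4C_1(1+1/\xi_0)$, so that $C_1(1+|\xi|)\leq A|\xi|/4$. Call a pair $(u,G)$ of Lipschitz functions \emph{controlled} if
\[
G>0,\qquad|u|^2\leq G,\qquad|\nabla u|\leq A|\xi|\sqrt G,\qquad|\nabla G|\leq2A|\xi|G .
\]
Let $N$ be a large integer, to be fixed in Step~2. For a controlled pair, put
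\[
\wt u\coloneqq\cM^Nu,\qquad\overline G\coloneqq\sum_{v\in\cE^N}p_v\cdot G\circ v,\qquad\wt G\coloneqq\tfrac12\bigl(\overline G+|\wt u|^2\bigr).
\]
Expanding the square gives the variance identity
\begin{equation}\label{eqVar}
\overline G-|\wt u|^2=\sum_{v\in\cE^N}p_v\Bigl(\bigl(G-|u|^2\bigr)\circ v+\bigl|e^{\I\theta_v}u\circ v-\wt u\bigr|^2\Bigr).
\end{equation}
In particular, $|\wt u|^2\leq\wt G\leq\overline G\leq2\wt G$. Termwise differentiation and the Cauchy--Schwarz inequality give $|\nabla\wt u|\leq\frac12A|\xi|\overline G{}^{1/2}$ and $|\nabla\overline G|\leq A|\xi|\overline G$. It follows that $|\nabla\wt G|\leq A|\xi|\overline G$. So $(\wt u,\wt G)$ is controlled.

For $\eta\in(0,1/4)$, let $E\coloneqq\{y\in X:|\wt u(y)|^2\leq(1-2\eta)\overline G(y)\}$. Then
\begin{equation}\label{eqDamp}
\wt G\leq(1-\eta\mathbf{1}_E)\,\overline G .
\end{equation}

\smallskip
\emph{Step 2: cancellation.} Take $c_*$, $w_\pm$, $H$, and $\cV$ from Lemma~\ref{lmNLI}. Let $p_*>0$, which depends on $N$, be a lower bound for the functions $p_v$ with $v\in\cV\cup\{w_+,w_-\}$.

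\smallskip
\emph{Claim.} We can fix $N$ and $c_1\in(0,1)$ so that for each $c_2\in(0,c_1)$ there is $\eta$ with the following property. If $(u,G)$ is controlled, $w\in\cS$, and $c_2\leq|\xi|\,|w'(0)|\leq c_1$, then $wv(X)\subseteq E$ for some $v\in\cV$.
\smallskip

In the proof of the claim, $C$ is independent of $N$, $c_2$, and $\eta$. Put $\kappa\coloneqq|\xi|\,|w'(0)|$, and take $v_1,v_2$ from Lemma~\ref{lmNLI}. Suppose that there are points $y_i\in wv_i(X)\setminus E$ for $i=1,2$. Write $u_\pm\coloneqq e^{\I\theta_{w_\pm}}u\circ w_\pm$. At $y_1$ and at $y_2$ we have $|\wt u|^2>\overline G/2$. Moreover, by (\ref{eqVar}), both $|u_\pm-\wt u|^2$ and $G\circ w_\pm-|u_\pm|^2$ are at most $2\eta\overline G/p_*$ there. If $\eta/p_*$ is small, then at these two points
\begin{equation}\label{eqAlign}
|u_+/u_--1|\leq C\sqrt{\eta/p_*}\qquad\text{and}\qquad G\circ w_\pm\leq2|u\circ w_\pm|^2 .
\end{equation}

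We have $|y_1-y_2|\leq C|w'(0)|$. So the segment from $w_\pm(y_1)$ to $w_\pm(y_2)$ has length at most $C20^{-N}\kappa/|\xi|$. For large $N$, the function $G$ varies by a factor of at most $2$ along it. The bound on $|\nabla u|$ and the second part of (\ref{eqAlign}) then give
\[
\bigl|u(w_\pm(y_2))/u(w_\pm(y_1))-1\bigr|\leq CA\,20^{-N}\kappa .
\]
Combining this with the first part of (\ref{eqAlign}), we see that $\Theta\coloneqq\Re(\xi(H(y_1)-H(y_2)))$ satisfies
\[
|e^{\I\Theta}-1|\leq C\sqrt{\eta/p_*}+CA\,20^{-N}\kappa .
\]

On the other hand, $c_*\kappa\leq|\Theta|\leq C\kappa$ by Lemma~\ref{lmNLI} and the bound $|H'|\leq2C_0$. Fix $c_1$ so small that $|\Theta|\leq1$. Then $|e^{\I\Theta}-1|\geq c_*\kappa/2$. Fix $N$ so large that $CA\,20^{-N}\leq c_*/4$ and $N\log20\geq C_0+1$. We obtain $c_*c_2/4\leq C\sqrt{\eta/p_*}$, which fails for small $\eta$. This proves the claim.

\smallskip
\emph{Step 3: a random word.} Let $\|u\|\leq1$. The pair $(u,1)$ is controlled. Iterating Step~1 gives controlled pairs $(\cM^{Nj}u,G_j)$ and sets $E_j$, $j\in\N$, where $E_j$ is the set $E$ of the $j$-th iteration. Put $E_0\coloneqq X$. The number $\eta$ is fixed in Step~4.

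Fix $y\in X$ and $k\in\N$. Choose $(w_1,\dots,w_k)\in(\cE^N)^k$ at random, with probability $p_{w_1\cdots w_k}(y)$. Iterating (\ref{eqDamp}), we get
\begin{equation}\label{eqFK}
|\cM^{Nk}u(y)|^2\leq G_k(y)\leq2\,\mathbb{E}\prod_{j=0}^{k-1}\bigl(1-\eta\mathbf{1}_{E_j}(w_{j+1}\cdots w_k(y))\bigr).
\end{equation}
The factor $2$ compensates for the term $j=0$.

We reveal $w_1,w_2,\dots$ in this order. The probability that $w_1\cdots w_i=w$ is an average of values of $p_w$. With $C_2\coloneqq e^{4C_1}$, it follows that
\begin{equation}\label{eqGibbs}
C_2^{-1}\inf p_v\leq\mathbb{P}(w_{i+1}=v\mid w_1,\dots,w_i)\leq C_2\sup p_v\qquad\text{for }v\in\cE^N .
\end{equation}

Put $Y_0\coloneqq0$, $Y_i\coloneqq-\log|(w_1\cdots w_i)'(0)|$, and $\Delta_j\coloneqq Y_{j+1}-Y_j$. By Proposition~\ref{propIFS}~(ii),
\begin{equation}\label{eqCocycle}
\bigl|Y_i-Y_j+\log|(w_{j+1}\cdots w_i)'(0)|\bigr|\leq C_0\qquad\text{for }j<i .
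\end{equation}
In particular, $\Delta_j\geq1$. Let $2\gamma>0$ be the minimum of $t-t_*$ on $\cK$. By (\ref{eqTail}), (\ref{eqGibbs}), and (\ref{eqCocycle}), the conditional expectation of $e^{2\gamma\Delta_j}$ given $w_1,\dots,w_j$ is at most $C$. So that of $\exp(\gamma\Delta_j\mathbf{1}_{\Delta_j>B})$ is at most $1+Ce^{-\gamma B}$. Fix $B\geq1$ so that this is at most $e^{\gamma/8}$. Markov's inequality gives
\begin{equation}\label{eqLD}
\mathbb{P}\biggl(\sum_{j=0}^{k-1}\Delta_j\mathbf{1}_{\Delta_j>B}>\frac k4\biggr)\leq e^{-\gamma k/8}.
\end{equation}

\smallskip
\emph{Step 4: visits to the sets $E_j$.} Fix a constant $T_0\geq C_0-\log c_1$ with $T_0+\log\xi_0\geq1$, and put $T\coloneqq T_0+\log|\xi|$. Let $\eta$ be given by the claim for $c_2\coloneqq e^{-T_0-B-C_0}$.

Consider the indices $0\leq i<k$. At most $T+1$ of them satisfy $Y_i<T$. For each of the others there is a unique $j=j(i)<i$ with $Y_j\leq Y_i-T<Y_{j+1}$. Each $j$ arises from at most $2\Delta_j$ indices $i$. Call $i$ \emph{usable} if $Y_i\geq T$ and $\Delta_{j(i)}\leq B$. This depends only on $w_1,\dots,w_i$. Outside the event in (\ref{eqLD}), the number $\mathsf U$ of usable indices is at least $k/2-T-1$.

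Let $i$ be usable and $j=j(i)$. Then $T\leq Y_i-Y_j\leq T+B$. By (\ref{eqCocycle}), the claim applies to the word $w_{j+1}\cdots w_i$. Call $i$ \emph{successful} if $w_{j+1}\cdots w_{i+1}(X)\subseteq E_j$. By the claim and (\ref{eqGibbs}), a usable index is successful with conditional probability at least $p_*/C_2$.

Let $\mathsf S$ be the number of successful indices. At least $\mathsf S/(2B)$ factors of the product in (\ref{eqFK}) are equal to $1-\eta$. So this product is at most $\alpha^{\mathsf S}$, where $\alpha\coloneqq(1-\eta)^{1/(2B)}$. Put $\beta\coloneqq1-(1-\alpha)p_*/C_2<1$. Successive conditioning gives $\mathbb{E}(\alpha^{\mathsf S}\beta^{-\mathsf U})\leq1$. With (\ref{eqLD}), we obtain
\[
\|\cM^{Nk}u\|_\infty^2\leq2\beta^{k/2-T-1}+2e^{-\gamma k/8}.
\]

\smallskip
\emph{Step 5: conclusion.} The number $\beta^{-T}$ is bounded by a constant times a power of $1+|\xi|$. Given $n$, use the last estimate with $k=\lfloor n/(2N)\rfloor$, and apply (\ref{eqLY}) to the first $Nk$ and to the remaining $n-Nk$ iterates. This yields $A_1>0$ and $\vartheta_1\in(1/2,1)$ such that
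\[
\|\cL^n\|\leq C\Lambda^n\|\cM^n\|\leq C(1+|\xi|)^{A_1}(\vartheta_1\Lambda)^n\qquad\text{for all }n\geq0 .
\]
By Lemma~\ref{lmTrace} with $\Pi=0$, we get $|\cZ_k|\leq C(1+|\xi|)^{A_1+1}(\vartheta_1\Lambda)^k$. A weighted geometric mean of this and the bound $|\cZ_k|\leq C\Lambda^k$ proves the proposition, with $\vartheta\coloneqq\vartheta_1^{1/(A_1+1)}$.
\end{proof}

\section{Proofs of Theorems~\ref{thmC}, \ref{thmB}, \ref{thmA}, and~\ref{thmE}}\label{sctProofs}

\begin{proof}[Proof of Theorem~\ref{thmC}]
We first show that for some $t_*\in(0,\delta)$,
\begin{equation}\label{eqMissed}
\sum_{R(\tau)\leq1}|\lambda(\tau)|^{-t_*}<+\infty .
\end{equation}
Choose $r$ and $\eta$ such that (\ref{eqGap}) holds with an exponent less than $\delta$. Since $N_r(\tau)$ does not decrease as $r$ decreases, we may assume that $r\leq r_*$. It remains to consider the cycles with $|\lambda(\tau)|<e^{N_r(\tau)/\eta}$.

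Take $n_0$ from Proposition~\ref{propMany} for a $(\delta,0)$-conformal measure. The remaining cycles with $N_r(\tau)<n_0$ have an $r$-univalent point and a bounded multiplier. By Lemma~\ref{lmKoebe} their periods are bounded, so they are finite in number. For $k\in\N$, those with $kn_0\leq N_r(\tau)<(k+1)n_0$ contribute at most $2^{-k}e^{(\delta-t_*)(k+1)n_0/\eta}$ to (\ref{eqMissed}). This is summable in $k$ if $t_*$ is close to $\delta$, which proves (\ref{eqMissed}).

By Lemma~\ref{lmCoding}, condition (\ref{eqTail}) holds with $z_*=1$. We set $z=1$ for the rest of the proof. By (\ref{eqMissed}), the series
\[
\Xi(s,\ell)\coloneqq-\sum_{R(\tau)=0}\log\bigl(1-\hol(\tau)^\ell|\lambda(\tau)|^{-s}\bigr)
\]
is holomorphic and bounded on $\Re(s)>t_*$, uniformly in $\ell$. By (\ref{eqZeta}) and (\ref{eqLambda}), if $\Lambda(1,\Re(s))<1$, then $\zeta_f(s,\ell)$ converges absolutely and
\begin{equation}\label{eqFactor}
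\zeta_f(s,\ell)=\exp\biggl(\Xi(s,\ell)+\sum_{k=1}^{+\infty}\frac{\cZ_k(1,s,\ell)}{k}\biggr).
\end{equation}

The sets $w(U)$, $w\in\cE^k$, are disjoint, and their conformal measures are comparable to $|w'(0)|^\delta$. So $\Lambda(1,\delta)\leq1$. If the inequality were strict, then $\Lambda(1,t)<1$ for some $t<\delta$, contrary to Theorem~\ref{thmKnown}~(i). Hence $\Lambda(1,\delta)=1$. By Proposition~\ref{propIFS}~(ii),
\begin{equation}\label{eqDecay}
\Lambda(1,t)\leq20^{-(t-\delta)}\qquad\text{for }t\geq\delta .
\end{equation}
This proves the convergence for $\Re(s)>\delta$.

Next, consider $(s,\ell)=(\delta,0)$, where $\cL$ is conjugate to $\cM$ and all $\theta_w$ vanish. By (\ref{eqLY}) and Hennion's theorem \cite{He93}, $\cM$ is power bounded and has essential spectral radius at most $1/20$. Let $\cM u=\mu u$ with $|\mu|=1$ and $u\neq0$, and let $|u|$ attain its maximum at $y$. By strict convexity, $u(w(y))=\mu^ku(y)$ for all $w\in\cE^k$. So $u\circ w=\mu^ku(y)+\bigO(20^{-k})$ on $X$, and therefore $u=\mu^{-k}\cM^ku=u(y)+\bigO(20^{-k})$. Thus $u$ is constant and $\mu=1$. We conclude that $1$ is an algebraically simple eigenvalue, and that the rest of the spectrum lies in a smaller disk.

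By Corollary~\ref{corLow}, there are $\xi_0\in(0,1)$ and a holomorphic function $\mu$ on $\{|s-\delta|<3\xi_0\}$ such that $\sum_k(\cZ_k(1,s,0)-\mu(s)^k)/k$ converges uniformly there. For real $s$ near $\delta$ we have $\mu(s)=\Lambda(1,s)$, so $\mu'(\delta)\neq0$ by (\ref{eqDecay}). After decreasing $\xi_0$, the point $\delta$ is the only zero of $1-\mu$. By (\ref{eqFactor}), $(1-\mu(s))\zeta_f(s,0)$ extends to a non-vanishing holomorphic function on this disk.

Finally, apply Proposition~\ref{propDolgopyat} with this $\xi_0$ and $\cK\coloneqq\{1\}\times[(t_*+\delta)/2,\delta+1]$. For small $\epsilon>0$ we have $\vartheta\Lambda(1,\delta-2\epsilon)<1$. Then the exponent in (\ref{eqFactor}) converges locally uniformly, and is $\bigO(1+|\xi|)$, for $|\Re(s)-\delta|\leq2\epsilon$ and $|\xi|\geq\xi_0$. This gives the extension, and Cauchy's estimate gives (\ref{eqLogDer}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
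Clearly (iii) implies (ii). If $f$ is exceptional, then by Theorem~\ref{thmRigid}~(iii) the function $\pi_f$ is constant on $[a^n,a^{n+1})$ for all large $n$. This is incompatible with (ii).

Assume (i), and take $\epsilon<\delta$ from Theorem~\ref{thmC}. Write $l(\tau)\coloneqq\log|\lambda(\tau)|$. Since $\zeta_f(s,0)$ converges for $s>\delta$, only finitely many $l(\tau)$ lie below any given bound. For permitted $\ell$, put
\[
\Theta_\ell(Y)\coloneqq\sum_{\tau\in\Orb(f),\ k\in\N:\ kl(\tau)\leq Y}l(\tau)\hol(\tau)^{k\ell}.
\]
Then $-\zeta_f'(s,\ell)/\zeta_f(s,\ell)=\int e^{-sy}\,\mathrm{d}\Theta_\ell(y)$ for $\Re(s)>\delta$. For $Y\geq1$ and $\kappa\coloneqq e^{-\epsilon Y/4}$, the function
\[
F(y)\coloneqq\frac1{2\pi\I}\int_{\Re(s)=\delta+\epsilon}e^{s(Y-y)}\Bigl(\frac{e^{s\kappa}-1}{s\kappa}\Bigr)^3\frac{\mathrm{d}s}{s}
\]
is the indicator of $(-\infty,Y]$, averaged three times over translations by $[0,\kappa]$. So $\mathbf{1}_{(-\infty,Y]}\leq F\leq\mathbf{1}_{(-\infty,Y+3\kappa]}$. Integrate against $\mathrm{d}\Theta_\ell$ and move the contour to $\Re(s)=\delta-\epsilon$, using (\ref{eqLogDer}). This gives
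\[
\int F\,\mathrm{d}\Theta_\ell=\mathbf{1}_{\ell=0}\frac{e^{\delta Y}}{\delta}(1+\bigO(\kappa))+\bigO\bigl((1+|\ell|)\kappa^{-3}e^{(\delta-\epsilon)Y}\bigr).
\]
The same estimate holds for the translate $F(\cdot+3\kappa)$. We can now remove the smoothing, first for $\ell=0$ by monotonicity, and then for all permitted $\ell$ because $|\mathrm{d}\Theta_\ell|\leq\mathrm{d}\Theta_0$. The result is
\[
\Theta_\ell(Y)=\mathbf{1}_{\ell=0}\,e^{\delta Y}/\delta+\bigO\bigl((1+|\ell|)e^{(\delta-\epsilon/4)Y}\bigr).
\]

The terms with $k\geq2$ contribute at most $Y\pi_f(e^{Y/2})=\bigO(Ye^{\delta Y/2})$. By partial summation,
\begin{equation}\label{eqWeyl}
\sum_{|\lambda(\tau)|\leq T}\hol(\tau)^\ell=\mathbf{1}_{\ell=0}\Li(T^\delta)+\bigO\bigl((1+|\ell|)T^{\delta-\epsilon/4}\bigr).
\end{equation}
For $\ell=0$ this is (iii). If $J$ is not contained in a circle, then every $\ell$ is permitted. The Erd\H{o}s--Tur\'an inequality and (\ref{eqWeyl}) give, for each $M\in\N$ and each arc $S$,
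\[
\bigl|\pi_f(T,S)-|S|\pi_f(T)\bigr|\leq C\bigl(T^\delta/M+MT^{\delta-\epsilon/4}\bigr).
\]
Taking $M\coloneqq\lceil T^{\epsilon/8}\rceil$ completes the proof.
\end{proof}

Theorem~\ref{thmA} follows from Theorems~\ref{thmB}, \ref{thmD}, and~\ref{thmKnown}~(iii).

\begin{proof}[Proof of Theorem~\ref{thmE}]
In this proof, $\epsilon>0$ may decrease from line to line.

\smallskip
\emph{Step 1: the tail.} Put $\chi\coloneqq\frac14\log d$. Apply Proposition~\ref{propFew}, and then Proposition~\ref{propMany} to the measure of maximal entropy with $k=\lfloor\eta n/n_0\rfloor$. We get
\begin{equation}\label{eqMissedMME}
\card\bigl\{\tau:|\tau|=n,\ |\lambda(\tau)|\geq e^{\chi n},\ R(\tau)\leq1\bigr\}=\bigO(d^ne^{-\epsilon n}).
\end{equation}
The letters $\phi$ of order $n$ with $|\phi'(x_\phi)|>e^{-\chi n}$ have disjoint images in $D(2)$. By Koebe's theorem each image contains a disk of radius $e^{-\chi n}/2$. So there are at most $16d^{n/2}$ such letters. By Lemma~\ref{lmCoding}, the total number of letters of order $n$ is $\bigO(d^ne^{-\epsilon n})$. Since $|\phi'(0)|\geq C^{-1}L^{-n_\phi}$, condition (\ref{eqTail}) holds for some $z_*>1/d$ and $t_*<0$.

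Put $\mu_0(z)\coloneqq\sum_{\phi\in\cE}z^{n_\phi}$. Then $\cZ_k(z,0,0)=\mu_0(z)^k$ and $\Lambda(|z|,0)=\mu_0(|z|)$. As the sets $\phi(U)$ are disjoint subsets of $U$, we have $\mu_0(1/d)\leq1$. If the inequality were strict, then (\ref{eqZeta}) would give $Z_n(0,0)=\bigO(d^ne^{-\epsilon n})$. Together with (\ref{eqMissedMME}), this contradicts Theorem~\ref{thmKnown}~(ii). So $\mu_0(1/d)=1$. By Proposition~\ref{propIFS}~(iii), $1/d$ is the only zero of $1-\mu_0$ in $|z|\leq1/d$, and it is simple.

\smallskip
\emph{Step 2: small frequencies.} Fix $z_2\in(1/d,z_*)$ with $\mu_0(z_2)\leq2$, and let $|z|\leq z_2$. The operator $\cL_{z,0,0}$ multiplies constants by $\mu_0(z)$, and it contracts Lipschitz seminorms by a factor of at least $10$. So its spectrum outside $D(1/4)$ is empty or consists of the simple eigenvalue $\mu_0(z)$. By Corollary~\ref{corLow} and compactness, for all small $s$ we can define
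\[
\mathfrak{D}(z,s)\coloneqq
\begin{cases}
\exp\bigl(-\sum_k\cZ_k(z,s,0)/k\bigr)&\text{if }|\mu_0(z)|<3/4,\\
(1-\mu)\exp\bigl(-\sum_k(\cZ_k(z,s,0)-\mu^k)/k\bigr)&\text{if }|\mu_0(z)|>1/2,
\end{cases}
\]
where $\mu=\mu(z,s)$ is the perturbed eigenvalue. The two formulas agree where both apply. So $\mathfrak{D}$ is holomorphic, and $\mathfrak{D}(z,0)=1-\mu_0(z)$.

By Rouch\'e's theorem there is $z_1\in(1/d,z_2)$ such that, for small $s$, the function $\mathfrak{D}(\cdot,s)$ has exactly one zero in $|z|\leq z_1$. Write it as $e^{-Q(s)}$, where $Q$ is holomorphic, real on the real axis, and $Q(0)=\log d$. Cauchy's estimate for the logarithm of $\mathfrak{D}(z,s)/(1-ze^{Q(s)})$, together with (\ref{eqZeta}), gives
\begin{equation}\label{eqLow}
Z_n(s,0)=e^{nQ(s)}+\bigO(d^ne^{-\epsilon n})\qquad\text{uniformly for $s$ near $0$}.
\end{equation}
The map $f^n$ has at most $d^n+1$ fixed points. So all but $\bigO(d^ne^{-\epsilon n})$ of them occur in the sum $Z_n$, and the others may be ignored. Differentiating (\ref{eqLow}) and using Theorem~\ref{thmKnown}~(ii), we find $Q'(0)=-\chi_f$.

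\smallskip
\emph{Step 3: the other frequencies.} Given $\xi_0>0$, apply Proposition~\ref{propDolgopyat} with $\cK\coloneqq[1/d,z_2]\times\{0\}$. Choose $z_3\in(1/d,z_2)$ with $\vartheta\mu_0(z_3)<1$. Cauchy's estimate on $|z|=z_3$ and (\ref{eqZeta}) give
\begin{equation}\label{eqHigh}
|Z_n(\I b,\ell)|\leq C(1+|b|+|\ell|)\,d^ne^{-\epsilon n}
\end{equation}
for $b\in\R$ and permitted $\ell$ with $|b+\I\ell|\geq\xi_0$. The last assertion of the theorem follows by taking $b=0$ and using the Erd\H{o}s--Tur\'an inequality.

By (\ref{eqLow}), the variance of $\log|\lambda_x|$ over the points in the sum $Z_n$ is $nQ''(0)+o(1)$. So $Q''(0)\geq0$. If $Q''(0)=0$, then $|Z_n(\I\xi_0,0)|/Z_n(0,0)\to1$, contrary to (\ref{eqHigh}). Hence $\varsigma\coloneqq Q''(0)^{1/2}>0$. Fix $\xi_0\in(0,1)$ so small that for $|b|\leq\xi_0$, the estimate (\ref{eqLow}) holds at $s=\I b$ and $\Re(Q(\I b))\leq\log d-\varsigma^2b^2/4$.

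\smallskip
\emph{Step 4: Fourier inversion.} Let $\nu_n$ be the measure on $\R\times\mathbb{S}^1$ that puts mass $d^{-n}$ at $(\log|\lambda_x|-n\chi_f,\ \lambda_x/|\lambda_x|)$ for each $x$ in the sum $Z_n$. Let $\gamma_n$ be the product of the centered normal law of variance $\varsigma^2n$ and normalized length. Their Fourier transforms are
\[
\widehat\nu_n(b,\ell)=d^{-n}e^{\I bn\chi_f}Z_n(\I b,\ell)\qquad\text{and}\qquad\widehat\gamma_n(b,\ell)=\mathbf{1}_{\ell=0}\,e^{-\varsigma^2nb^2/2}.
\]
By (\ref{eqLow}), (\ref{eqHigh}), and Taylor's formula for $Q$, for all $b\in\R$ and permitted $\ell$,
\[
|\widehat\nu_n-\widehat\gamma_n|(b,\ell)\leq C\,\mathbf{1}_{\ell=0}\,n|b|^3e^{-\varsigma^2nb^2/4}+C(1+|b|+|\ell|)e^{-\epsilon n}.
\]
We keep this $\epsilon$ fixed from now on. Let $F$ be a smooth function with compact support on $\R\times\mathbb{S}^1$, independent of the second variable if $J$ lies in a circle. Fourier inversion gives
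\[
\Bigl|\int F\,\mathrm{d}\nu_n-\int F\,\mathrm{d}\gamma_n\Bigr|\leq Cn^{-1}\|F\|_{L^1}+Ce^{-\epsilon n}\|F\|_{W^{4,1}} .
\]

Suppose that $|I|,|S|\geq e^{-\epsilon n/9}$. Smoothing at scale $e^{-2\epsilon n/9}$ gives such functions $0\leq F_-\leq\mathbf{1}_{I\times S}\leq F_+$ with
\[
\|F_+-F_-\|_{L^1}\leq C|I|\,|S|e^{-\epsilon n/9}\qquad\text{and}\qquad\|F_\pm\|_{W^{4,1}}\leq C|I|\,|S|e^{8\epsilon n/9}.
\]
The densities of the measures $\gamma_n$ are uniformly bounded. Therefore $|\nu_n(I\times S)-\gamma_n(I\times S)|\leq C|I|\,|S|/n$. The fixed points ignored in Step~2 contribute $\bigO(e^{-\epsilon n})$, which this bound absorbs. The theorem follows, with $\epsilon/9$ in place of $\epsilon$.
\end{proof}

\end{document}
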